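\documentclass{article}
\usepackage{amssymb,amsmath}
\usepackage{cite}

\begin{document}

\begin{center}
\large \bf
Inelastic collisions of solitary waves in a one-dimensional granular lattice
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace*{3 mm}

\textit{Abstract:} Solitary waves in granular chains, like the compactons of their continual models, look almost unchanged after a collision. Simulations cannot decide whether the restoration is ever exact. We study this question analytically for the chain with a power-law force of any exponent $n>1$. First we show that two waves approaching each other with velocities $c_1>c_2$, $c_1>0$, leave a wake of definite sign. Its size at a distant site $k<0$ lies between $\exp(-Cn^{\alpha|k|})$ and $\exp(-bn^{\alpha|k|})$, where $\alpha=(c_1-c_2)/(3c_1-c_2)<1$. Next we prove that such a wake is incompatible with an elastic outcome. Hence all bright-bright and dark-dark collisions, overtaking or head-on, and all head-on bright-dark collisions are inelastic. No smallness, genericity or stability assumption is made.

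\section*{Introduction}
This paper concerns the interaction of solitary waves in Nesterenko's chain of granules \cite{Nester}. Vladimirov and Skurativskyi \cite{VS} formally derived an evolutionary PDE from this chain and showed that its bright and dark compactons pass a stability test. In their simulations the compactons regained their shapes after collisions, and the evolution agreed qualitatively with that of the chain. We work with the chain itself and prove that its waves are not restored exactly, whatever the two velocities are.

In section 1 we describe the model and review earlier work. In section 2 we construct the solution describing a collision and formulate the main results, Statements 3 and 4. Section 3 contains the central argument: the weak signal produced by the overlapping tails crosses a solitary wave without changing its sign. In section 4 we show that the resulting wake persists, and deduce inelasticity. Section 5 discusses the scope of the results.

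\section{The granular chain and its solitary waves}

Let $Q_k$ be the displacement of the $k$-th granule, $v_k=\dot Q_k$ and $r_k=Q_k-Q_{k+1}$. In suitable units,
\begin{equation}\label{chain}
\dot r_k=v_k-v_{k+1},\qquad \dot v_k=F(r_{k-1})-F(r_k),\qquad k\in\mathbb Z.
\end{equation}
We write $z_\pm=\max(\pm z,0)$ and allow either of the forces
\[
F(z)=z_+^n\qquad\mbox{or}\qquad F(z)=|z|^{n-1}z,\qquad n>1.
\]
The first describes beads which cannot pull each other; $n=3/2$ is the Hertz law. The second also supports waves of rarefaction. The energy density
\[
e_k=\frac{v_k^2}{2}+\frac{|F(r_k)|^{(n+1)/n}}{n+1}
\]
satisfies
\begin{equation}\label{flux}
\dot e_k=\phi_{k-1}-\phi_k,\qquad \phi_k=v_{k+1}F(r_k).
\end{equation}
System (\ref{chain}) is locally Lipschitz in $\ell^2\times\ell^2$. Its solutions are global, because the energy bounds $\|v\|_{\ell^2}$, and so $\|r\|_{\ell^2}$ grows at most linearly.

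The continual analog proposed in \cite{VS} is
\begin{equation}\label{PDE}
W_T+\left\{W^n+W^{\frac{n-1}{2}}\left[W^{\frac{n+1}{2}}\right]_{XX}\right\}_X=0.
\end{equation}
Its integrability was examined in \cite{SSV}. For $n=3$ the stability test has been superseded by the variational and spectral results of \cite{GHM,HRS}. For the chain, secondary waves produced by head-on collisions were found numerically in \cite{MSH} and experimentally in \cite{Sant}. Collisions in lattices with a positive speed of sound were studied near the KdV and Toda limits in \cite{HW,Shen}. These approximations do not apply to (\ref{chain}), where $F'(0)=0$, and we know of no published proof of inelasticity for this system.

The closest rigorous results concern the quartic KdV equation. Martel and Merle proved inelasticity for a small ratio of velocities \cite{MM11} and for ratios between $3/4$ and $1$ \cite{MM15}; Liu and Yang \cite{LY} have treated all ratios. From \cite{MM15} we borrow the idea of comparing a lower bound for the tail of a two-wave solution with the upper bound that elasticity would impose. The tails there are exponential and are governed by a linear equation with constant coefficients. Here the linearized force vanishes at rest, and the lower bound needs a different mechanism.

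For solutions decaying exponentially as $k\to-\infty$ we use the variables
\begin{equation}\label{pot}
y_k=\sum_{j<k}(k-j)\,r_j,\qquad \dot y_k=-\sum_{j\le k}v_j .
\end{equation}
Thus $-\dot y_k$ is the momentum of the half-chain $j\le k$. With $\Delta y_k=y_{k+1}-2y_k+y_{k-1}$, system (\ref{chain}) becomes
\begin{equation}\label{yeq}
\ddot y_k=F(\Delta y_k),\qquad r_k=\Delta y_k,\qquad v_k=\dot y_{k-1}-\dot y_k .
\end{equation}

The existence of solitary waves follows from \cite{FW,MacKay}. We use the following form of this result \cite{SK}. For every $n>1$ the equation
\begin{equation}\label{prof}
\Phi(x)=\int_{-1}^1(1-|z|)\,\Phi^n(x-z)\,dz
\end{equation}
has a continuous solution $\Phi\ge0$, $\Phi\not\equiv0$, which is nondecreasing for $x\le0$, nonincreasing for $x\ge0$, and vanishes at infinity. We call any such solution a profile; uniqueness is not needed. A profile is strictly positive, since a zero at $x$ would force it to vanish on $[x-1,x+1]$. Put
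\[
Y(x)=\int_{-\infty}^x(x-z)\,\Phi^n(z)\,dz,\qquad \nu=\frac{2}{n-1}.
\]
Then $Y(x+1)-2Y(x)+Y(x-1)=\Phi(x)$, so for every $c\neq0$
\begin{equation}\label{wave}
y_k=\epsilon|c|^\nu\,Y(k-ct-x_0),\qquad r_k=\epsilon|c|^\nu\,\Phi(k-ct-x_0)
\end{equation}
solves (\ref{yeq}). The wave is bright if $\epsilon=1$. For the odd force there is also the dark wave, $\epsilon=-1$.

Below, $b$ and $C$ are positive constants which may change from line to line. We repeatedly use the elementary implication
\begin{equation}\label{iter}
0\le\mu_l\to0,\quad \mu_{l+1}\le C\mu_l^n\quad\Longrightarrow\quad \mu_l\le C\exp(-bn^l).
\end{equation}
The doubly exponential decay of $\Phi$ is known \cite{Chat,EP}. We need it together with a lower bound.

\vspace{3mm}
{\bf Statement 1.} {\it Every profile satisfies
\[
\exp(-Cn^{|x|})\le\Phi(x)\le C\exp(-bn^{|x|}).
\]
For $x\le0$, bounds of the same form hold for $Y$ and $Y'$.}
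\vspace{3mm}

{\it Proof.} By reflection it suffices to estimate $\Phi$ for $x\ge0$. For $x\ge1$ and $0<h\le1$, equation (\ref{prof}) and monotonicity give
\[
\Phi(x)\le\Phi^n(x-1),\qquad \Phi(x+1-h)\ge\tfrac12h^2\Phi^n(x).
\]
The upper bound follows from (\ref{iter}). For the lower one, let $z_0=1$ and $z_{l+1}=z_l+1-2^{-l-1}$, so that $z_l\ge l$. The numbers $\lambda_l=-\log\Phi(z_l)$ satisfy $\lambda_{l+1}\le n\lambda_l+(2l+3)\log2$. Hence $\lambda_l\le Cn^l$, and monotonicity gives the bound for all $x\ge0$. The estimates of $Y$ and $Y'$ follow by integration. $\square$

\section{Two-wave solutions and their wakes}

Take two waves $Y^{(1)}_k(t)$, $Y^{(2)}_k(t)$ of the form (\ref{wave}), with nonzero velocities $c_1>c_2$, signs $\epsilon_1,\epsilon_2$, phases $x_1,x_2$ and arbitrary profiles. For large negative $t$ the first wave lies to the left of the second. Put
\[
R_k=\Delta Y^{(1)}_k,\qquad S_k=\Delta Y^{(2)}_k,\qquad \bar c=\frac{c_1+c_2}{2},\qquad d=\frac{c_1-c_2}{2}.
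\]
A solution $(r,v)$ is an {\it incoming two-wave solution} if its $\ell^2\times\ell^2$ distance from the sum of these waves decays faster than every exponential as $t\to-\infty$. It is an {\it outgoing two-wave solution} if its time reversal $(r(-t),-v(-t))$ is incoming for some pair of waves. Let $\|\eta\|=\sup_ke^{|k|}|\eta_k|$.

\vspace{3mm}
{\bf Statement 2.} {\it For each such pair there is exactly one incoming two-wave solution. It has the form $y=Y^{(1)}+Y^{(2)}+\eta$, where $\|\eta\|+\|\dot\eta\|$ is bounded on bounded time intervals and
\begin{equation}\label{eta}
\|\eta(t)\|+\|\dot\eta(t)\|\le C\exp(-bn^{d|t|}),\qquad t\le0 .
\end{equation}}

{\it Proof.} We use the standard construction by integration from infinity. The equation for $\eta$ is
\begin{equation}\label{etaeq}
\ddot\eta=F(R+S+\Delta\eta)-F(R+S)+s,
\end{equation}
where $s=F(R+S)-F(R)-F(S)$. We have $|s_k|\le C\min(|R_k|,|S_k|)$ and $\max_i|k-c_it|=d|t|+|k-\bar ct|$. So Statement 1 gives
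\begin{equation}\label{source}
|s_k(t)|\le C\exp\left(-bn^{d|t|+|k-\bar ct|}\right).
\end{equation}
With a smaller $b$, this implies $\|s(t)\|\le C\omega(t)$, where $\omega(t)=\exp(-bn^{d|t|})$. The first and second primitives of $\omega$, taken from $-\infty$, are $o(\omega(t))$ as $t\to-\infty$. Therefore, for large $T$, integrating the right side of (\ref{etaeq}) twice from $-\infty$ defines a contraction of the unit ball in the norm $\sup_{t\le-T}\|\eta(t)\|/\omega(t)$.

The fixed point satisfies (\ref{eta}) for $t\le-T$. Since $r$ stays bounded on bounded time intervals, Gronwall's inequality continues $\eta$, with finite norm, to all times. Finally, the distance between two incoming solutions at time $0$ is at most $e^{C|t|}$ times their distance at time $t<0$. Letting $t\to-\infty$ proves uniqueness. $\square$

\vspace{3mm}
The last estimate also shows that the solutions started from the exact sum of the two waves at time $-T$ converge to the incoming solution as $T\to\infty$. So this is the solution which a numerical collision experiment approximates.

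The mirror symmetry $(r_k,v_k)\to(r_{-k},-v_{1-k})$ allows us to assume $c_1>0$. The collision is then overtaking if $c_2>0$ and head-on if $c_2<0$. Our main results are the following.

\vspace{3mm}
{\bf Statement 3.} {\it Let $c_1>0$, and suppose that $\epsilon_1=\epsilon_2$ or $c_2<0$. Put
\[
\alpha=\frac{d}{c_1+d}=\frac{c_1-c_2}{3c_1-c_2}\in(0,1).
\]
For every $t_*\in\mathbb R$ there are $b,C,k_0>0$ such that, for all $k\le-k_0$, the incoming two-wave solution satisfies
\begin{equation}\label{wake}
\epsilon_2\,y_k(t_*),\ \ \epsilon_2\,\dot y_k(t_*)\ \in\ \left[\exp(-Cn^{\alpha|k|}),\ \exp(-bn^{\alpha|k|})\right].
\end{equation}}

{\bf Statement 4.} {\it Under the same assumptions the collision is inelastic, in the following sense.

(a) For every $\sigma>0$,
\[
\limsup_{t\to+\infty}\sum_{k\le\sigma t}e_k(t)>0 .
\]
In particular, after an overtaking collision the solution does not approach, in $\ell^2\times\ell^2$, any finite sum of solitary waves moving to the right, even if their phases may drift by $o(t)$.

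(b) If the collision is head-on, the solution is not an outgoing two-wave solution for any choice of the outgoing waves.

(c) If $F(z)=z_+^n$, then $\sum_{j\le k}v_j(t)\le-\exp(-Cn^{\alpha|k|})$ for all $k\le-k_0$ and all $t\ge0$.}
\vspace{3mm}

For $F(z)=z_+^n$ all waves are bright, so these statements cover every collision of two waves (\ref{wave}).

The value of $\alpha$ has a simple interpretation, which guides the proof. At a time $\tau<0$ the tails overlap most strongly about $d|\tau|$ sites ahead of the first wave. The signal created there passes through that wave and comes to rest equally far behind it, at $k=(c_1+d)\tau$. Thus $d|\tau|=\alpha|k|$.

\section{Transmission of a weak signal through a solitary wave}

On an interval $I=[t_-,t_-+T]$ write
\[
Jf(t)=\int_{t_-}^t(t-t')f(t')\,dt',\qquad f^*(t)=\sup_{t_-\le t'\le t}|f(t')|.
\]
We use Gronwall's inequality in the following form. If $m$ is bounded, $f\ge0$ is nondecreasing and $m\le f+KJm$, then $m\le f\cosh(T\sqrt K)$.

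Let $a_i(t)$, $i\in\mathbb Z$, be continuous, with $0\le a_i\le A$, and put $A_i=\max_Ia_i$. Fix a site $j$ and a continuous nondecreasing function $p\ge0$. Let $g$ be the unique bounded solution of
\begin{equation}\label{lin}
g_i=\delta_{ij}\,p+J[a_i\Delta g_i],\qquad i\in\mathbb Z .
\end{equation}
We compare it with the signal which only travels to the left:
\begin{equation}\label{direct}
h_j=p,\qquad h_i=J[a_ih_{i+1}],\quad i<j.
\end{equation}
All the $h_i$ are nonnegative and nondecreasing. Let $q_i$ be the least nonnegative number such that $Jh_i\le q_ih_i$ on $I$. Then $q_i\le T^2$.

\vspace{3mm}
{\bf Statement 5.} {\it There is $\delta=\delta(A,T)>0$ with the following property. If $k<j$ and
\begin{equation}\label{small}
A_k+\sum_{i=k}^jA_iq_i\le\delta,
\end{equation}
then $\frac12h_k\le g_k\le4T\dot g_k$ on $I$.}
\vspace{3mm}

{\it Proof.} The constants $K_0,K_1,K_2$ below depend only on $A$ and $T$. For $i\le j$ the function $m=\sup_{l<i}g_l^*$ satisfies $m\le AT^2g_i^*+4AJm$. Hence $g_{i-1}^*\le K_0g_i^*$. The same argument on the sites $l>j$ gives $g_{j+1}^*\le K_0g_j^*$. Inserting these bounds in (\ref{lin}), we obtain
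\[
|g_j-p|\le K_1A_jJg_j^*,\qquad |g_i-J[a_ig_{i+1}]|\le K_1A_iJg_i^*\quad(i<j).
\]
Suppose that $|g_{i+1}-h_{i+1}|\le\theta_{i+1}h_{i+1}$ with $\theta_{i+1}\le1$. Then
\[
|g_i-h_i|\le\theta_{i+1}h_i+K_1A_iJg_i^* .
\]
For $i=j$ this inequality holds unconditionally, with $\theta_{j+1}=0$. Since $h_i$ is nondecreasing, Gronwall's inequality gives $g_i^*\le K_2h_i$. Therefore
\[
|g_i-h_i|\le\theta_ih_i,\qquad \theta_i=\theta_{i+1}+K_1K_2A_iq_i .
\]
If $K_1K_2\delta\le1/4$, the induction continues down to $i=k$ with $\theta_i\le1/4$.

The function $h_k$ is convex and $h_k(t_-)=0$, so $h_k\le T\dot h_k$. Differentiating (\ref{lin}) at the site $k$, we find
\[
|\dot g_k-\dot h_k|\le\theta_{k+1}\dot h_k+K_1A_k\int_{t_-}^tg_k^*\,dt'
\le\left(\tfrac14+K_1K_2T^2\delta\right)\dot h_k .
\]
For small $\delta$ this gives $\dot g_k\ge\dot h_k/2$, whence $g_k\le2h_k\le4T\dot g_k$. $\square$

\vspace{3mm}
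We return to the two-wave solution of Statement 3. If $\epsilon_2=-1$, the force is odd and we may replace $y$ by $-y$. So from now on $\epsilon_2=1$. Put $\tau_k=k/(c_1+d)$.

\vspace{3mm}
{\bf Statement 6.} {\it There is $C_0$ such that, for each sufficiently large $B$ and all $k\le-k_0(B)$,
\begin{equation}\label{window}
\exp(-C_0n^{\alpha|k|})\le y_k(t)\le32B\,\dot y_k(t),\qquad \tau_k+\frac B2\le t\le\tau_k+B .
\end{equation}}

{\it Proof.} Let $B\ge2$ and write
\[
\tau=\tau_k,\qquad N=n^{\alpha|k|}=n^{d|\tau|},\qquad I=[\tau-B,\tau+B],
\]
\[
B'=(d+|\bar c|+1)B,\qquad \mathcal M=\{i\in\mathbb Z:\ |i-\bar c\tau|\le B'\}.
\]
Thus $t_-=\tau-B$ and $T=2B$. In this proof $b$ and $C$ are independent of $B$ and $k$, while $K$ may depend on $B$. We always take $|k|$ large in terms of $B$. Call a function {\it negligible} if it and its time derivative are bounded by
\[
K\exp(-bn^{\beta B}N),\qquad \beta=\min(1,d,c_1/2).
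\]

Denote by $F[z,z']=\int_0^1F'(z+\theta(z'-z))\,d\theta$ the divided difference of $F$. For bounded arguments,
\begin{equation}\label{slope}
F[z,z']\ge b\max(|F(z)|,|F(z')|).
\end{equation}
Indeed, for $z>0$ it is at least $z^{n-1}$ if $z'\ge0$, and at least $z^n/(z+|z'|)$ if $z'<0$. The other cases are symmetric or trivial.

\vspace{2mm}
{\it Step 1. Reduction to a linear system with nonnegative data.} We define a bounded sequence $u(t)$ which satisfies on $I$
\begin{equation}\label{usys}
u_i=p_i+f_i+J[a_i\Delta u_i],\qquad i\in\mathbb Z.
\end{equation}
Here $0\le a_i\le A$ with $A$ independent of $k$. The $f_i$ are negligible uniformly in $i$. The $p_i$ are nonnegative and nondecreasing, and vanish for $i\notin\mathcal M$. We also find a site $j_*\in\mathcal M$ such that
\begin{equation}\label{path}
p_{j_*}(\tau)\ge e^{-CN},\qquad \prod_{i=k}^{j_*-1}\ \min_{|t-\tau|\le1}a_i(t)\ge e^{-CN}.
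\end{equation}

{\it Equal signs, $\epsilon_1=1$.} Take $u=\eta$, $a_i=F[R_i+S_i,r_i]$, and $p_i=Js_i$ for $i\in\mathcal M$. These $p_i$ have the required properties, since
\[
s_i=(R_i+S_i)^n-R_i^n-S_i^n\ge(2^n-2)\min(R_i,S_i)^n>0 .
\]
By (\ref{etaeq}), $f_i$ consists of $\eta_i(t_-)+(t-t_-)\dot\eta_i(t_-)$ and, for $i\notin\mathcal M$, of $Js_i$. The first part is negligible by (\ref{eta}). The second is negligible by (\ref{source}), because $d|t|+|i-\bar ct|\ge d|\tau|+B$ for $i\notin\mathcal M$ and $t\in I$.

Take $j_*=\lfloor\bar c\tau\rfloor$. Statement 1 gives $s_{j_*}\ge e^{-CN}$ on $[\tau-1,\tau]$, which proves the first bound in (\ref{path}). For $|t-\tau|\le1$, inequality (\ref{slope}) gives
\begin{equation}\label{alow}
a_i\ge b|R_i|^n\ge\exp(-Cn^{|i-c_1\tau|}).
\end{equation}
As $|i-c_1\tau|\le d|\tau|$ for $k\le i\le j_*$, summing a geometric series proves the second bound.

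{\it Opposite signs, $\epsilon_1=-1$, $c_2<0$.} The sequence $w=Y^{(2)}+\eta$ satisfies
\[
\ddot w_i=F[R_i,r_i]\,\Delta w_i .
\]
By Statement 1 and (\ref{eta}), there is $m_1>0$, independent of $B$, with the following property. For large negative $t$ and $\bar ct+m_1\le i\le c_2t-|x_2|$, both $S_i$ and $Y_i^{(2)}$ are at least $\exp(-Cn^{c_2t-i})\ge8\|\eta(t)\|$. For these $i$,
\begin{equation}\label{wpos}
w_i\ge\tfrac12Y_i^{(2)},\qquad r_i-R_i\ge\tfrac12S_i .
\end{equation}
Let $B\ge m_1+1$ and $j_*=\max\mathcal M$. Then (\ref{wpos}) holds on all of $I$ for $i=j_*$ and $i=j_*+1$.

Put $u_i=w_i$ and $a_i=F[R_i,r_i]$ for $i\le j_*$, and $u_i=a_i=0$ for $i>j_*$. For $i\in\mathcal M$ put
\[
p_i=Y^{(2)}_i(t_-)+(t-t_-)\dot Y^{(2)}_i(t_-)+\delta_{ij_*}J[a_{j_*}w_{j_*+1}].
\]
Since $c_2<0$, we have $\dot Y^{(2)}_i>0$, so $p_i$ is nonnegative and nondecreasing. The terms $f_i$ come from the data of $\eta$ at $t_-$, and from the data of $Y^{(2)}$ to the left of $\mathcal M$, where $c_2t_--i\ge d|\tau|+B$. Both are negligible.

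Now let $|t-\tau|\le1$. For $k\le i\le\bar c\tau+m_1+|\bar c|$ we use (\ref{alow}), which remains valid. For the remaining $i\le j_*$, (\ref{slope}) and (\ref{wpos}) give
\[
a_i\ge bS_i^n\ge\exp(-Cn^{c_2\tau-i}),\qquad 0\le c_2\tau-i\le d|\tau|.
\]
Also $w_{j_*+1}\ge e^{-CN}$. These estimates prove (\ref{path}).

\vspace{2mm}
{\it Step 2. Verification of (\ref{small}).} Fix $j\in\mathcal M$ and take $p=p_j$ in (\ref{lin}) and (\ref{direct}). For $k\le i\le j$ and $t\in I$ we have $|S_i|+|\Delta\eta_i|\le Ke^{-N/K}$. Hence, in both cases,
\begin{equation}\label{aup}
a_i\le C|R_i|^{n-1}+Ke^{-N/K}.
\end{equation}
Moreover, uniformly for $t\in I$ and bounded $i-c_1\tau$,
\begin{equation}\label{aasym}
a_i=(1+o(1))\,n|R_i|^{n-1}\qquad(k\to-\infty).
\end{equation}
There are $O(|k|)$ sites between $k$ and $j$, and $q_i\le T^2$. By (\ref{aup}) and Statement 1 we can therefore fix $L>c_1B+|x_1|$ so that, for large $|k|$, the term $A_k$ and the sites with $|i-c_1\tau|>L$ contribute at most $\delta/2$ to (\ref{small}).

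In the core $|i-c_1\tau|\le L$ the numbers $A_i$ are not small. We show that the $q_i$ are small there instead. Suppose that $f\ge0$ and that $f/(t-t_-)^l$ is nondecreasing. The substitution $t'=t_-+\theta(t-t_-)$ shows that $Jf/(t-t_-)^{l+2}$ is nondecreasing and that
\begin{equation}\label{steep}
Jf\le\frac{T^2}{(l+1)(l+2)}\,f .
\end{equation}
Let $i_1$ be the first site to the right of the core, and fix an integer $m\ge1$. For $i\ge i_1$ the function $|R_i|$ is nondecreasing on $I$, because the wave is approaching these sites. Define
\[
\tilde h_{i_1+m}=h_{i_1+m},\qquad \tilde h_i=J[n|R_i|^{n-1}\tilde h_{i+1}],\quad i_1\le i<i_1+m .
\]
Then $\tilde h_{i_1}/(t-t_-)^{2m}$ is nondecreasing. By (\ref{aasym}), $\frac12\tilde h_{i_1}\le h_{i_1}\le2\tilde h_{i_1}$ for large $|k|$. So (\ref{steep}) gives $q_{i_1}\le T^2/m^2$.

In the core, (\ref{aasym}) gives $A_i\le\rho\min_Ia_i$, with $\rho\ge1$ depending on $B$ and $L$ but not on $m$ or $k$. Therefore
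\[
Jh_i\le A_iJJh_{i+1}\le A_iq_{i+1}Jh_{i+1}\le\rho\,q_{i+1}h_i ,
\]
that is, $q_i\le\rho q_{i+1}$. The contribution of the core to (\ref{small}) is thus at most $(2L+1)A\rho^{2L+1}T^2/m^2$. We choose $m$ to make this less than $\delta/2$. Then (\ref{small}) holds for all large $|k|$ and all $j\in\mathcal M$.

\vspace{2mm}
{\it Step 3. Size of the transmitted signal.} Let $G$ be the sum over $j\in\mathcal M$ of the functions $g_k$ from Step 2. By linearity of (\ref{usys}) and Gronwall's inequality, $u_k-G$ is negligible. By Statement 5 every term of $G$ is nonnegative, and $G\le8B\dot G$.

For a lower bound, keep only the term $j=j_*$ and restrict the integrations in (\ref{direct}) to $[\tau,\tau+1]$. Since $j_*-k=O(|k|)$, (\ref{path}) gives
\[
G(t)\ge\frac{e^{-2CN}}{2\,(2j_*-2k)!}\ge e^{-C_1N},\qquad \tau+1\le t\le\tau+B,
\]
with $C_1$ independent of $B$.

On $[\tau+B/2,\tau+B]$ we have $c_2t-k\ge c_1t-k\ge d|\tau|+c_1B/2$. So $Y^{(1)}_k$ and $Y^{(2)}_k$ are negligible there, and hence so is $y_k-G$. Take $B$ so large that $bn^{\beta B}\ge2C_1$. For large $|k|$ we then have $G/2\le y_k\le2G$ and $\dot y_k\ge\dot G/2$, which proves (\ref{window}). $\square$

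\section{Persistence of the wake and inelasticity of collisions}

{\it Proof of Statement 3.} Fix $B\ge2/(c_1+d)$ for which Statement 6 holds. Constants may now depend on $B$ and $t_*$, and all sites considered are large and negative. Put
\[
t_i=\tau_i+B,\qquad I_i=[\tau_i+B/2,\,t_*].
\]
By the choice of $B$, the interval $[t_i,t_*]$ is contained in $I_{i-1}\cap I_{i+1}$. Its length $\ell_i$ satisfies $32B\le\ell_i\le C|i|$. Statements 1 and 2 give $|y_i|\le Ce^{-|i|}$ on $I_i$, and
\begin{equation}\label{start}
|y_i|+|\dot y_i|\le\exp(-bn^{\alpha|i|})\qquad\mbox{on }[\tau_i+B/2,\,t_i].
\end{equation}

{\it Upper bounds.} The quantity
\[
U_k=\sup_{i\le k}|i|^\nu\max_{I_i}|y_i|
\]
tends to zero as $k\to-\infty$. Since $n\nu=\nu+2$, equation (\ref{yeq}) gives $|\ddot y_i|\le C|i|^{-\nu-2}U_{i+1}^n$ on $[t_i,t_*]$. Integrating twice and using (\ref{start}), we get
\[
U_k\le\exp(-b_1n^{\alpha|k|})+C_2U_{k+1}^n
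\]
with some $b_1,C_2>0$.

Choose $0<\theta\le1/2$ with $C_2\theta^{n-n^\alpha}\le1/2$, and then $k_1$ with $U_{k_1}\le\theta$. Let $E_k=\exp(-b_2n^{\alpha|k|})$, where $b_2$ is defined by $E_{k_1}=\theta$. Taking $|k_1|$ large, we may assume $b_2\le b_1/2$. If $k<k_1$ and $U_{k+1}\le E_{k+1}$, then $U_k\le E_k^2+E_k/2\le E_k$. By induction this proves the upper bound for $y_k$ in (\ref{wake}). A single integration of the bound for $\ddot y_k$ proves it for $\dot y_k$.

{\it Lower bounds.} Put
\[
Z_k=\sup_{i\le k}|i|^\nu\max_{I_i}(y_i)_-\le U_k .
\]
On $[t_i,t_*]$ we have $\Delta y_i\ge-2(y_i)_+-C|i|^{-\nu}Z_{i+1}$. Since $F(z)\ge-z_-^n$, it follows that
\begin{equation}\label{dineq}
\ddot y_i\ge-\kappa_i(y_i)_+-\gamma_i,\qquad \kappa_i=Ce^{-(n-1)|i|},\quad \gamma_i=C|i|^{-\nu-2}Z_{i+1}^n .
\end{equation}
Let $M(t)$ be the maximum of $\dot y_i$ on $[t_i,t]$. By (\ref{window}), $M(t)>0$ and $y_i\le2\ell_iM(t)$ on $[t_i,t]$. Integrate (\ref{dineq}) from the point where this maximum is attained up to $t$. As $\kappa_i\ell_i^2\le1/4$ for large $|i|$, we obtain $\dot y_i(t)\ge M(t)/2-\ell_i\gamma_i$. Therefore
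\begin{equation}\label{keep}
\dot y_i(t)\ge\tfrac12\dot y_i(t_i)-\ell_i\gamma_i,\qquad y_i(t)\ge y_i(t_i)-\ell_i^2\gamma_i .
\end{equation}
By (\ref{window}), $y_i>0$ on $[\tau_i+B/2,t_i]$. So the second inequality gives $Z_k\le CZ_{k+1}^n$, and (\ref{iter}) yields $Z_k\le C\exp(-bn^{|k|})$. Because $\alpha<1$, the terms containing $\gamma_i$ in (\ref{keep}) are $o(\exp(-C_0n^{\alpha|i|}))$. The lower bounds in (\ref{wake}) now follow from (\ref{window}) and (\ref{keep}). $\square$

\vspace{3mm}
{\it Proof of Statement 4.} (a) Suppose that $\sum_{k\le\sigma t}e_k(t)\to0$ as $t\to+\infty$. We show that the left tail at $t=0$ is then too thin for (\ref{wake}).

We begin with a weighted energy estimate of the kind used in \cite{MM15} and, for lattices, in \cite{Miz}. The flux in (\ref{flux}) satisfies
\[
|\phi_k|\le C\,e_k^{\frac{n}{n+1}-\frac12}\,(e_k+e_{k+1}),
\]
and the exponent is positive. Hence $\sum_k|\phi_k|\le C$, and there is $X$ such that
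\begin{equation}\label{slow}
|\phi_k|\le\frac{\sigma}{12}(e_k+e_{k+1})\qquad\mbox{for }t\ge0,\quad k\le\sigma t-X .
\end{equation}
For large $t$ this follows from our assumption, and for bounded $t$ from continuity of the solution in $\ell^2\times\ell^2$.

Fix $t_0\ge0$ and a site $l$ with $x=\sigma t_0-l\ge0$. For $t\ge t_0$ put
\[
\chi(z)=\frac1{1+e^z},\qquad z_k=k-l-\frac\sigma2(t-t_0),\qquad \mathcal E(t)=\sum_k\chi(z_k)\,e_k .
\]
By (\ref{flux}),
\[
\dot{\mathcal E}=\frac\sigma2\sum_k|\chi'(z_k)|\,e_k+\sum_k\left(\chi(z_{k+1})-\chi(z_k)\right)\phi_k .
\]
Since $|\chi''|\le|\chi'|$, we have $|\chi(z+1)-\chi(z)|\le3\min(|\chi'(z)|,|\chi'(z+1)|)$. So by (\ref{slow}) the first sum absorbs the terms of the second with $k\le\sigma t-X$. In the other terms $z_k\ge x-X+\sigma(t-t_0)/2$. Thus
\[
\dot{\mathcal E}\ge-Ce^{-x-\sigma(t-t_0)/2}.
\]
Our assumption and conservation of energy give $\mathcal E(t)\to0$. Integrating, we get $e_l(t_0)\le2\mathcal E(t_0)\le Ce^{-x}$. In other words,
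\begin{equation}\label{expdec}
e_k(t)\le Ce^{-(\sigma t-k)},\qquad t\ge0,\quad k\le\sigma t .
\end{equation}

Next we improve this bound. By (\ref{expdec}), each $v_k$ tends to zero, and each $r_k$ has a limit $r_k^\infty$ with $F(r_k^\infty)=0$. For both forces $|F(r_k)|\le|r_k-r_k^\infty|^n$. Integrating $\ddot r_k=\Delta F(r)_k$ twice from $+\infty$, we find
\[
|F(r_k(t))|\le\left|\int_t^\infty(t'-t)\,\Delta F(r(t'))_k\,dt'\right|^n .
\]
Define
\[
\mu(x)=\sup\left\{(\sigma t-k)^{\nu+2}|F(r_k(t))|:\ t\ge0,\ \sigma t-k\ge x\right\}.
\]
By (\ref{expdec}), $\mu(x)\to0$ as $x\to\infty$. If $\sigma t-k\ge x\ge2$, the last integral is at most $C\mu(x-1)(\sigma t-k)^{-\nu}$ in absolute value. Since $n\nu=\nu+2$, we obtain $\mu(x)\le C\mu(x-1)^n$. By (\ref{iter}), $\mu(x)\le C\exp(-bn^x)$. Consequently, for $k<0$,
\[
|v_k(0)|\le\int_0^\infty\left(|F(r_{k-1})|+|F(r_k)|\right)dt\le C\exp(-bn^{|k|}).
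\]
By (\ref{pot}), a bound of the same form holds for $|\dot y_k(0)|$. As $\alpha<1$, this contradicts (\ref{wake}). For the last assertion of (a), take $\sigma$ smaller than all the outgoing velocities.

(b) Suppose that the solution is also outgoing. Assume first that both outgoing waves move in the same direction. The mirror symmetry preserves head-on collisions, so we may assume that they move to the right. This contradicts (a).

Otherwise the time-reversed solution also describes a head-on collision, and by (\ref{pot}) it corresponds to $y_k(-t)$. Statement 3, applied to it, gives $y_k(0)\dot y_k(0)<0$ for all large negative $k$. Applied to the original solution, it gives $y_k(0)\dot y_k(0)>0$. This is again a contradiction.

(c) Here $\epsilon_2=1$ and $\ddot y_k=F(r_k)\ge0$, so $\dot y_k(t)\ge\dot y_k(0)$ for $t\ge0$. It remains to use (\ref{pot}) and (\ref{wake}). $\square$

\section{Conclusion and discussion}

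In a chain of beads with any exponent $n>1$, no two bell-shaped solitary waves collide elastically, in the sense of Statement 4. For the odd force the same is true of all pairs of equal sign and of all head-on pairs. By (\ref{wake}), the tail of the two-wave solution obeys the exact law
\[
\lim_{k\to-\infty}\frac1{|k|}\log\log\frac1{|\sum_{j\le k}v_j(t)|}=\frac{c_1-c_2}{3c_1-c_2}\,\log n ,
\]
whereas for a single wave the limit is $\log n$. For $c_2=-c_1$ we get $\alpha=1/2$. For the ratio $c_2/c_1=1/4$, used in the compacton simulations of \cite{VS}, we get $\alpha=3/11$.

The wake is deposited long before the waves meet, and it is doubly exponentially small in their separation. So our results are compatible with the visually perfect restoration of shapes reported in \cite{VS}. They also show a difference between the chain and its continual analog: compactons of (\ref{PDE}) with disjoint supports can be superposed exactly, so they leave no such wake before contact.

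Several questions are not settled here. We do not treat collisions in (\ref{PDE}) itself. Overtaking bright-dark collisions are not covered, because there the source $s$ changes sign and $\dot Y^{(2)}<0$, so neither reduction of Step 1 applies. Statement 4(a) gives no explicit lower bound for the residual energy. Finally, Statement 4(b) shows that the incoming and outgoing solutions defined in section 2 never coincide. To exclude also a slower convergence to two counter-propagating waves, one would need uniqueness in Statement 2 in a correspondingly wider class.

\end{document}
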